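\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,geometry,hyperref}
\newcommand{\RR}{\mathbf{R}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\ve}{\varepsilon}
\newcommand{\ud}{\,\mathrm{d}}
\newcommand{\loc}{\mathrm{loc}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\title{The Burgers equation with critical random initial datum}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
We solve the two-dimensional viscous Burgers equation
\[
\partial_t u=\tfrac12\Delta u-u\,\partial_1u\;,\qquad u(0,\cdot)=\lambda\eta\;,
\]
started from a white noise $\eta$. The problem is scaling critical. For every fixed $\lambda>0$, with neither renormalisation nor a weak coupling scaling, regularised solutions converge to a limit that is independent of the regularisation. The limit is the unique solution in a class of weakly dependent fields. It is self-similar and not Gaussian, and it governs the large-time behaviour of solutions with short-range random data. The proof rests on a multiscale estimate for the environment seen from a directed polymer. We also construct non-Gaussian solutions in the supercritical dimensions three and four.
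\end{abstract}

\tableofcontents

\section{Introduction}

We study the viscous Burgers equation in the plane,
\begin{equation}\label{e:main}
\partial_t u=\tfrac12\Delta u-u\,\partial_1u\;,\qquad u(0,\cdot)=\lambda\eta\;,
\end{equation}
where $\lambda>0$ and $\eta$ is a white noise on $\RR^2$. The change of variables
\begin{equation}\label{e:scaling}
u^\delta(t,x)=\delta\,u(\delta^2t,\delta x)
\end{equation}
maps solutions to solutions and preserves the law of the datum. The nonlinearity is therefore as strong as the Laplacian on every scale, and subcritical solution theories give no meaning to \eqref{e:main}.

Gabriel, Rosati and Zygouras \cite{GRZ} considered the Allen--Cahn equation with the same datum and the same scaling symmetry, as a first step towards a theory of critical equations. They let the coupling vanish logarithmically with the regularisation and found a Gaussian limit. This leaves a basic question. Can a critical equation with white noise datum have a well-defined solution at \emph{fixed} coupling, in which the nonlinearity survives on all scales?

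For the cubic nonlinearity there is a visible obstruction: the term $3\EE[u^2]u$, which drives the limit in \cite{GRZ}, has a coefficient of order $1/t$ in the first Picard iterate. Its counterpart in \eqref{e:main} is $\frac12\partial_1\EE[u^2]=0$, which makes the Burgers equation the natural place to ask the question. The critical difficulty remains: all Picard iterates have the same homogeneity, and for $\lambda$ of order one there is no small parameter.

We answer the question positively for \eqref{e:main}, at every coupling. Let $p_t$ be the heat kernel and let $u_\ve$ be the solution with datum $\lambda\,p_{\ve^2}\star\eta$.

\begin{theorem}\label{thm:main}
For every $\lambda>0$ there is a smooth random field $U=U^\lambda$ on $(0,\infty)\times\RR^2$ such that, for all $k$, all $p<\infty$ and all compact $K\subset(0,\infty)\times\RR^2$,
\[
\lim_{\ve\to0}\EE\big[\|u_\ve-U\|_{C^k(K)}^p\big]=0\;.
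\]
Moreover:
\begin{enumerate}
\item[(i)] $U$ solves \eqref{e:main} classically for $t>0$, and $\EE|\langle U(t)-\lambda\eta,\varphi\rangle|^2\leqslant C_\lambda\, t\|\nabla\varphi\|_{L^2}^2$ for all test functions $\varphi$. It is the only local solution with datum $\lambda\eta$, in the sense of Definition~\ref{def:sol}.
\item[(ii)] The same limit is obtained from any $(\Lambda,\ve)$-admissible data (Definition~\ref{def:adm}, with $\Lambda$ fixed) that converge to $\lambda\eta$ in probability when tested against Schwartz functions. This covers every smooth compactly supported mollifier.
\item[(iii)] The law of $U$ is invariant under \eqref{e:scaling}. One has $\EE[U(t,x)^2]=c(\lambda)/t$, where $c(\lambda)$ is comparable to $\min\{\lambda^2,\lambda^{4/3}\}$ with universal constants.
\item[(iv)] For every $t>0$ the field $U(t,\cdot)$ is not Gaussian.
\end{enumerate}
\end{theorem}

Thus the fields $U^\lambda$ form a line of non-Gaussian fixed points of the scaling, and existence and uniqueness persist for all $\lambda$. These fixed points attract short-range data, which need not be Gaussian. An example covered by the next result is $v=\Psi(q\star\eta)-\EE\Psi(q\star\eta)$, with $\Psi$ Lipschitz and $q\in C_c^\infty$.

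\begin{theorem}\label{thm:univ}
Let $v$ be a $(\Lambda,1)$-admissible field on $\RR^2$ with a finite range of dependence, and set $\lambda^2=\int\EE[v(0)v(x)]\ud x$. If $u$ is the solution with datum $v$, then $u^\delta$ converges in law to $U^\lambda$ in $C((0,\infty)\times\RR^2)$ as $\delta\to\infty$. Here $U^0=0$.
\end{theorem}

Let us compare with earlier work. Subcritical random data for nonlinear heat equations are treated in \cite{HLR,CM}. Castillo and Dunlap \cite{CD} extended \cite{GRZ} to a large class of critical reaction terms, still with logarithmic attenuation. Piernot and Ying \cite{PY} proved a central limit theorem at large scales for the cubic equation in $d\geqslant3$. In \cite{GRZ,CD,PY} the limits are Gaussian. So are the known limits of the two-dimensional Burgers equation \emph{forced} by conservative noise, at weak coupling \cite{CGT} and, after a logarithmic correction, at fixed coupling \cite{CMT}. Non-Gaussian critical limits are known for stochastic heat equations with logarithmically small multiplicative noise \cite{DG,CSZ}. Burgers equations that are linearised by the Cole--Hopf transformation can be analysed by explicit formulas; see \cite{FM} for white noise data on the line and \cite{FLR} for log-correlated potentials. That transformation does not apply to \eqref{e:main}, whose nonlinearity acts in only one of the two directions of diffusion. To our knowledge, Theorem~\ref{thm:main} is the first construction, at fixed coupling, of a non-Gaussian solution with white noise datum for a scaling critical parabolic equation that cannot be linearised.

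Our argument uses no expansion. Uniform bounds come from combining the Gaussian Poincar\'e inequality with the positivity of the linearised flow, an idea taken from \cite{CD,PY}. We add to it the Oleinik inequality, used for convection--diffusion equations in several dimensions in \cite{EVZ}, and a stationarity identity in the spirit of second class particles \cite{BQS}. These bounds give tightness. The main issue is uniqueness, because two regularisations differ by a relative error of order one on the smallest scale and this error could be passed on from each scale to the next. We exclude this by following the difference of the two potentials along a backward diffusion, where it is essentially a martingale. The key estimate says that this diffusion cannot concentrate on rare local configurations, however many scales it has crossed. Combining a maximum principle with independence across space is familiar from homogenisation in non-divergence form \cite{CS}, and our induction on scales is of the usual percolation type.

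We end with a result beyond the critical dimension. In $d\geqslant3$ the rescaling that preserves white noise multiplies the nonlinearity by $\delta^{1-d/2}$, which diverges on small scales. Solutions can exist nonetheless.

\begin{theorem}\label{thm:super}
Let $d\in\{3,4\}$ and $\lambda>0$, and define $u_\ve$ as above on $\RR^d$. The pairs $(u_\ve,\eta)$ are tight in $L^2_{\loc}((0,\infty)\times\RR^d)\times\mathcal S'$. For every limit point $(U,\eta)$ as $\ve\to0$, the field $U$ is a non-Gaussian weak solution of \eqref{e:main} for $t>0$, and
\[
\EE|\langle U(t)-\lambda\eta,\varphi\rangle|^2\leqslant C_\lambda\big(t+t^{(5-d)/3}\big)\|\nabla\varphi\|_{L^2}^2\;.
\]
\end{theorem}

We do not prove uniqueness in $d=3,4$, and we obtain no rate of convergence in Theorem~\ref{thm:main}.

\subsection*{Outline of the paper}
Section~\ref{sec:tools} introduces the two diffusions attached to the equation and the notion of local solution. In Section~\ref{sec:proof} we prove Theorems~\ref{thm:main} and~\ref{thm:univ}, taking Propositions~\ref{p:local} and~\ref{p:key} for granted. These are established in Sections~\ref{sec:apriori} and~\ref{sec:key}. Section~\ref{sec:super} proves Theorem~\ref{thm:super}, and the Appendix contains two parabolic estimates.

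\subsection*{Notation}
We write $p_t(x)=(2\pi t)^{-d/2}e^{-|x|^2/2t}$, $P_tf=p_t\star f$ and $\langle x\rangle=(1+|x|^2)^{1/2}$. The norm of $L^p(\PP)$ is $\|\cdot\|_p$, and $D$ is the Malliavin derivative. A field is \emph{stationary} if it is a function of $\eta$ that commutes with spatial translations. Expectations and norms of stationary fields are taken at $x=0$. Bold letters $\bP,\bE$ refer to diffusions in a frozen realisation of $\eta$. Constants $C$ may change from line to line.

\section{Particles, polymers and local fields}\label{sec:tools}

Sections~\ref{sec:data} and~\ref{sec:particles} apply in every dimension $d\geqslant2$. From Section~\ref{sec:localfields} until the end of Section~\ref{sec:key}, $d=2$.

\subsection{Admissible data}\label{sec:data}
We use the Gaussian Poincar\'e inequalities \cite{Nualart}: for $p\geqslant2$ and Borel sets $A$,
\begin{equation}\label{e:poinc}
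\|F-\EE F\|_p\leqslant C_p\big\|\|DF\|_{L^2}\big\|_p\;,\qquad
\big\|F-\EE[F\,|\,\eta|_A]\big\|_2^2\leqslant\int_{A^c}\|D_yF\|_2^2\ud y\;,
\end{equation}
with $C_2=1$.

\begin{definition}\label{def:adm}
A continuous, centred, stationary field $v$ is \emph{$(\Lambda,\ve)$-admissible} if it is Malliavin differentiable and $|D_yv(x)|\leqslant\Lambda\,p_r(x-y)$ for some $r\in(0,\ve^2]$.
\end{definition}

For such $v$, \eqref{e:poinc} gives
\begin{equation}\label{e:data}
\|\langle v,\varphi\rangle\|_p\leqslant C_p\Lambda\|\varphi\|_{L^2}\;,
\end{equation}
and $P_av$ is $(\Lambda,\sqrt{\ve^2+a})$-admissible. If $d=2$, then $\delta v(\delta\,\cdot)$ is $(\Lambda,\ve/\delta)$-admissible with respect to the white noise $\delta\eta(\delta\,\cdot)$.

A bounded continuous datum has a unique bounded solution, which is smooth for $t>0$. For two stationary solutions with data $v,v'$ bounded by a constant, Kato's inequality yields
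\begin{equation}\label{e:contr}
\|u(t)-u'(t)\|_1\leqslant\|v-v'\|_1\;.
\end{equation}
If $v$ is admissible, then so is the field obtained by truncating it at $\pm M$ and subtracting the mean, with the same parameters. We define the solution with datum $v$ as the limit $M\to\infty$ of the corresponding solutions, which exists by \eqref{e:contr}. It therefore suffices to prove a priori estimates for bounded data, with constants independent of the bound.

\subsection{Particles}\label{sec:particles}
Let $u$ be the solution with a bounded $(\Lambda,\ve)$-admissible datum $v$. The linearised equation
\begin{equation}\label{e:FP}
\partial_tk=\tfrac12\Delta k-\partial_1(uk)
\end{equation}
is the Fokker--Planck equation of the \emph{particle} $\mathrm dX_t=u(t,X_t)e_1\ud t+\mathrm dB_t$. Let $k(t,\cdot\,;z)$ be the density of $X_t$ when $X_0=z$. By the chain rule,
\begin{equation}\label{e:chain}
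D_yu(t,x)=\int k(t,x;z)\,D_yv(z)\ud z\;.
\end{equation}

\begin{lemma}\label{l:particle}
For $t>0$, $p\geqslant1$ and $\varphi\in L^1\cap L^2$,
\begin{gather}
\rho(t,x):=\int k(t,x;z)\ud z=1-t\,\partial_1u(t,x)\;,\qquad\text{so that}\qquad\partial_1u\leqslant1/t\;,\label{e:rho}\\
\EE\bE_0|u(t,X_t)|^p=\|u(t)\|_p^p\;,\label{e:seen}\\
\|D\langle u(t),\varphi\rangle\|_{L^2}^2\leqslant\Lambda^2\langle\rho(t),\varphi^2\rangle\;,\qquad\|\langle u(t),\varphi\rangle\|_2\leqslant\Lambda\|\varphi\|_{L^2}\;.\label{e:var}
\end{gather}
\end{lemma}

\begin{proof}
The function $\partial_1u$ solves \eqref{e:FP}, and a direct computation shows that $1-t\partial_1u$ does too. It is bounded on finite time intervals and tends to $1$ as $t\to0$, because $|\nabla u|=O(t^{-1/2})$. Uniqueness for \eqref{e:FP} gives \eqref{e:rho}.

By stationarity, the left side of \eqref{e:seen} equals $\EE[\rho|u|^p]$. Since $|u|^p\partial_1u$ is the derivative of a stationary field, it has mean zero, and \eqref{e:seen} follows.

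Put $w(z)=\bE_z\varphi(X_t)$. By \eqref{e:chain} and the inequalities of Young and Jensen,
\[
\|D\langle u(t),\varphi\rangle\|_{L^2}^2\leqslant\Lambda^2\|w\|_{L^2}^2\leqslant\Lambda^2\langle\rho(t),\varphi^2\rangle\;.
\]
The last bound in \eqref{e:var} follows from \eqref{e:poinc}, because $\EE u=0$ and $\EE\rho=1$.
\end{proof}

We will use the following elementary fact several times. If $m\geqslant0$ is bounded and $0<\alpha<A$, then
\begin{equation}\label{e:ode}
m\leqslant-\tfrac tA\,m'+Bt^{-\alpha}\ \text{ for all }t>0\qquad\Longrightarrow\qquad m\leqslant\tfrac{A}{A-\alpha}Bt^{-\alpha}\;.
\end{equation}
It is proved by integrating $(t^Am)'\leqslant ABt^{A-\alpha-1}$.

\begin{lemma}\label{l:energy}
Let $e(t)=\EE[u(t)^2]$. With $C$ depending only on $d$,
\begin{gather}
e(t)\leqslant C\min\big\{\Lambda^2t^{-d/2},\ \Lambda^{4/3}t^{-(d+1)/3}\big\}\;,\label{e:energy}\\
\|\langle u(t)-v,\varphi\rangle\|_2\leqslant\Lambda\Big(\sqrt t\,\|\nabla\varphi\|_{L^2}+\|\partial_1\varphi\|_{L^2}\int_0^t\sqrt{e(s)}\ud s\Big)\;.\label{e:initial}
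\end{gather}
\end{lemma}

\begin{proof}
We have $e'=-\EE|\nabla u|^2$. Comparing $u$ with $P_{at}u$ and using \eqref{e:var} gives
\[
e\leqslant-Cat\,e'+C\Lambda^2(at)^{-d/2}\;.
\]
For small fixed $a$, \eqref{e:ode} yields the first bound in \eqref{e:energy}.

For the second, let $\bar u$ be the convolution of $u$ with the heat kernel at time $at$ in the variables $x_2,\dots,x_d$ only. Since $\partial_1\bar u\leqslant1/t$, for every $L>0$
\[
\frac1L\int_0^L\bar u(re_1)\ud r-\frac Lt\leqslant\bar u(0)\leqslant\frac1L\int_{-L}^0\bar u(re_1)\ud r+\frac Lt\;.
\]
With \eqref{e:var} we obtain $e\leqslant-Cat\,e'+C\Lambda^2L^{-1}(at)^{-(d-1)/2}+CL^2t^{-2}$. Choose $L^3=\Lambda^2t^{(5-d)/2}$ and apply \eqref{e:ode}.

With $w$ as in the previous proof, the square of the left side of \eqref{e:initial} is at most $\Lambda^2\EE\|w-\varphi\|_{L^2}^2$. By Jensen's inequality and stationarity, this is at most
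\[
\Lambda^2\,\EE\bE_0\|\varphi(\cdot+X_t)-\varphi\|_{L^2}^2\;.
\]
Now write $X_t=B_t+e_1\int_0^tu(s,X_s)\ud s$ and use \eqref{e:seen}.
\end{proof}

\subsection{Local fields and local solutions}\label{sec:localfields}
Let $\mathcal F_r$ be generated by the noise in the horizontal strip $\{|y_2|\leqslant r\}$.

\begin{definition}
A stationary field $f$ is \emph{local at scale $\ell$}, with constants $(C_p)_{p\geqslant1}$, if for all $p,R\geqslant1$
\[
\|f(0)\|_p\leqslant C_p\;,\qquad\big\|f(0)-\EE[f(0)\,|\,\mathcal F_{R\ell}]\big\|_2\leqslant C_pR^{-p}\;.
\]
\end{definition}

A field that is local at scale $\ell$ is local at every larger scale, with the same constants. The following operations preserve locality at scale $\ell$, with controlled constants:
\begin{itemize}
\item sums and compositions with Lipschitz maps;
\item products, by H\"older's inequality and interpolation between $L^2(\PP)$ and $L^6(\PP)$;
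\item the action of $P_a$ for $a\leqslant\ell^2$, by splitting the convolution at $|y_2|=R\ell/2$.
\end{itemize}
Since disjoint strips carry independent noises, $|\mathrm{Cov}(f(0),f(x))|\leqslant C\langle x_2/\ell\rangle^{-2}$. Consequently
\begin{equation}\label{e:lln}
\mathrm{Var}(P_af)\leqslant C\ell/\sqrt a\;.
\end{equation}

\begin{definition}\label{def:sol}
Let $\ve\geqslant0$, and let $v$ be an admissible field or a multiple of $\eta$. A stationary field $u$ on $(0,\infty)\times\RR^2$ is an \emph{$\ve$-local solution} with datum $v$ if there is a centred stationary field $H$, called its potential, such that:
\begin{enumerate}
\item[(a)] $u$ and $H$ are smooth, and their $C^k$ norms on compact sets have finite moments of all orders;
\item[(b)] $u(t)=P_tv+\partial_1H(t)$, \ $\partial_tH=\frac12\Delta H-\frac12(u^2-\EE u^2)$, \ and \ $\partial_1u\leqslant1/t$;
\item[(c)] $\sqrt t\,u(t)$ and $H(t)$ are local at scale $\sqrt t$, with constants independent of $t>\ve^2$.
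\end{enumerate}
For $\ve=0$ we simply speak of a \emph{local solution}.
\end{definition}

Condition (b) implies the Burgers equation. The scaling \eqref{e:scaling} turns $\ve$-local solutions into $\ve/\delta$-local solutions with the same constants. By Lemma~\ref{l:reg}, for $t>4\ve^2$ and all $j,p$,
\begin{equation}\label{e:smooth}
\Big\|\sup_{[t/2,t]\times B_{\sqrt t}}\big(\sqrt t\,|\nabla^ju|+|\nabla^jH|\big)\Big\|_p\leqslant C_{j,p}\,t^{-j/2}\;.
\end{equation}

\subsection{Polymers}\label{sec:polymers}
Fix two $\ve$-local solutions $u,u'$ and put $b=(u+u')/2$. By (a) and Borel--Cantelli, $b$ grows sublinearly in space on compact time intervals. The \emph{polymer} $(Y_s)_{0<s\leqslant t}$, with law $\bP_{t,x}$, runs backwards in time from $Y_t=x$:
\[
Y_s=x-e_1\int_s^tb(r,Y_r)\ud r+B_{t-s}\;.
\]
Its second coordinate is a Brownian motion, whatever the environment. We set $T_{s,t}f(x)=\bE_{t,x}f(Y_s)$. As a function of $(t,x)$, this solves
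\begin{equation}\label{e:G}
\partial_tG=\tfrac12\Delta G-b\,\partial_1G\;.
\end{equation}

\begin{lemma}\label{l:polymer}
For $\ve^2<s\leqslant t$, stationary $f\geqslant0$ and $p\geqslant4$,
\begin{equation}\label{e:crude}
\EE\,T_{s,t}f\leqslant\frac ts\,\EE f\;,\qquad\EE\bE_{t,0}|Y_s|^p\leqslant C_p\,t^{p/2}\;.
\end{equation}
\end{lemma}

\begin{proof}
By monotone convergence we may take $f$ bounded. Testing \eqref{e:G} against a bump function and using stationarity gives
\[
\tfrac{\mathrm d}{\mathrm dt}\EE G=\EE[G\,\partial_1b]\leqslant\tfrac1t\,\EE G\;,
\]
which proves the first bound. Applied to $f=|b(r)|^p$, it shows that $(\EE\bE_{t,0}|b(r,Y_r)|^p)^{1/p}\leqslant C(t/r)^{1/p}r^{-1/2}$. Integration in $r$ gives the second bound.
\end{proof}

\section{Outline and proof of main result}\label{sec:proof}

\subsection{From polymer estimates to stability}
The first ingredient is an a priori estimate, proved in Section~\ref{sec:apriori}.

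\begin{proposition}\label{p:local}
The solution with a $(\Lambda,\ve)$-admissible datum is $\ve$-local, with constants that depend only on $\Lambda$.
\end{proposition}

The second ingredient is continuity of the solution map in a weak topology on the data.

\begin{proposition}\label{p:stab}
Fix a family of locality constants. For every $\theta_0>0$ there is $\kappa\in(0,\frac12)$ with the following property. If $u,u'$ are $\kappa$-local solutions with these constants, with data $v,v'$ and potentials $H,H'$, and if $\|P_\kappa(v-v')\|_4\leqslant\kappa$, then
\[
\|H(1)-H'(1)\|_1+\|u(1)-u'(1)\|_1\leqslant\theta_0\;.
\]
\end{proposition}

The idea is that $g=H-H'$ essentially solves \eqref{e:G}, so $g(s,Y_s)$ is essentially a martingale as $s$ decreases. Each scale on which $g$ fluctuates should contribute a fixed amount to its variance. If the total variance is bounded, then $g$ must be nearly constant on some small scale, and the maximum principle should carry this to time $1$.

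All three steps need control of the environment seen from the polymer. The factor $t/s$ in \eqref{e:crude} is useless here, since it grows with the number of scales. The following estimate, proved in Section~\ref{sec:key}, removes this factor for local observables.

\begin{proposition}\label{p:key}
Let $\gamma=1/180$ and $\ve^2<s\leqslant t$. In the setting of Section~\ref{sec:polymers}, if $f\geqslant0$ is local at scale $\sqrt s$, then
\[
\EE\,T_{s,t}f\leqslant C\,(\EE f)^\gamma\;.
\]
The constant depends only on the locality constants of $f$, $u$ and $u'$. In particular, it does not depend on $t/s$.
\end{proposition}

\subsection{Proof of Theorems~\ref{thm:main} and~\ref{thm:univ}}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
For each fixed $\kappa$ we have $\|P_\kappa(p_{\ve^2}-p_{\ve'^2})\star\eta\|_4\to0$ as $\ve,\ve'\to0$. By Propositions~\ref{p:local} and~\ref{p:stab} and scaling, $u_\ve(t,0)$ and its potential are Cauchy in $L^1(\PP)$ for every $t>0$. The bounds \eqref{e:smooth} and the equations control all space-time derivatives. Interpolation therefore upgrades this to convergence in $L^p(\PP;C^k(K))$. Conditions (a)--(c) pass to the limit, so $U$ is a local solution with datum $\lambda\eta$.

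Proposition~\ref{p:stab} with $v=v'=\lambda\eta$, together with scaling, gives uniqueness. The estimate in (i) follows from \eqref{e:initial} and \eqref{e:energy}.

For (ii), the assumed convergence and \eqref{e:data} imply $\|P_\kappa(v_\ve-\lambda\eta)\|_4\to0$ for every $\kappa$. We apply Proposition~\ref{p:stab} to $U$ and the solution with datum $v_\ve$.

For (iii), $U^\delta$ is a local solution whose datum is $\lambda$ times the white noise $\delta\eta(\delta\,\cdot)$. By uniqueness it has the law of $U$. Thus $\EE[U(t)^2]=c/t$ with $c=c(\lambda)$, and the upper bound on $c$ is \eqref{e:energy}. For the lower bound, dominated convergence in \eqref{e:initial} gives
\[
\|\langle U(1)-\lambda\eta,\varphi\rangle\|_2\leqslant\lambda\big(\|\nabla\varphi\|_{L^2}+2\sqrt c\,\|\partial_1\varphi\|_{L^2}\big)\;.
\]
Take for $\varphi$ a fixed smooth probability density, stretched by $A(1+\sqrt c)$ horizontally and by $A$ vertically. For a large universal $A$, the right side is at most $\frac\lambda2\|\varphi\|_{L^2}$. Hence
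\[
c\geqslant\|\langle U(1),\varphi\rangle\|_2^2\geqslant\frac{\lambda^2}4\|\varphi\|_{L^2}^2\geqslant\frac{\lambda^2}{C(1+\sqrt c)}\;,
\]
which gives $c\geqslant C^{-1}\min\{\lambda^2,\lambda^{4/3}\}$.

For (iv), suppose that $U(t,\cdot)$ is Gaussian. Then $\partial_1U(t,0)$ is a centred Gaussian variable bounded above by $1/t$, so it vanishes. By stationarity and scaling, $\partial_1U\equiv0$. This contradicts (i), tested against $\partial_1\varphi$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:univ}]
The datum $v^\delta=\delta v(\delta\,\cdot)$ of $u^\delta$ is $(\Lambda,1/\delta)$-admissible. Let $u^{\delta,a}$ be the solution with datum $P_av^\delta$. By \eqref{e:data},
\[
\|P_\kappa(v^\delta-P_av^\delta)\|_4\leqslant C\Lambda\|p_\kappa-p_{\kappa+a}\|_{L^2}\;.
\]
So Proposition~\ref{p:stab} and \eqref{e:smooth} show that $u^\delta-u^{\delta,a}\to0$ locally uniformly in probability, as first $\delta\to\infty$ and then $a\to0$.

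Fix $a$. The central limit theorem for finitely dependent fields and the bound \eqref{e:data} show that $P_av^\delta$ converges in law to $\lambda P_a\eta$ in $C(\RR^2)$. On uniformly bounded data, the solution map is continuous for locally uniform convergence, by parabolic compactness and uniqueness. By \eqref{e:contr} and \eqref{e:data}, truncating the data at $\pm M$ causes an error in $L^1(\PP)$ that vanishes as $M\to\infty$, uniformly in $\delta$. Hence $u^{\delta,a}$ converges in law to the solution with datum $\lambda P_a\eta$. As $a\to0$, this solution converges to $U^\lambda$ by Theorem~\ref{thm:main}.
\end{proof}

It remains to derive stability from the key estimate.

\begin{proof}[Proof of Proposition~\ref{p:stab}]
The field $g=H-H'$ is centred, and $g(t)$ is local at scale $\sqrt t$ for $t\geqslant\kappa$. By Definition~\ref{def:sol}(b),
\[
\partial_tg=\tfrac12\Delta g-b\,\partial_1g+m(t)-b\,P_t(v-v')\;,
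\]
where $m(t)=\frac12\EE[u^2-u'^2]$ is deterministic. For $t\geqslant\kappa$, the last term has $L^2(\PP)$ norm at most $C\kappa t^{-1/2}$. All fields grow at most polynomially in space. It\^o's formula and \eqref{e:crude} therefore give, for $\kappa\leqslant s\leqslant t\leqslant1$,
\begin{equation}\label{e:rep}
g(t)=T_{s,t}g(s)+\int_s^tm(r)\ud r+E_{s,t}\;,\qquad\|E_{s,t}\|_2\leqslant C\kappa/s\;.
\end{equation}
Let $\mathbb Q$ be the joint law of $\eta$ and of the polymer started at $(1,0)$. Fix $\theta\in(0,1)$.

\medskip\noindent
\emph{Step 1: fluctuations of $g$ produce variance.} For $L\geqslant2$, let $V_s(y)$ be the variance of $g(s,Y_s)$ under $\bP_{Ls,y}$. We claim that there are $L$ and $\beta>0$, depending only on $\theta$ and the locality constants, such that for $\kappa\leqslant s\leqslant1/L$
\begin{equation}\label{e:claim}
\|g(s)\|_1\geqslant\theta\qquad\Longrightarrow\qquad\EE\,T_{Ls,1}V_s\geqslant\beta\;.
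\end{equation}

Assume that $\|g(s)\|_1\geqslant\theta$. The positive and negative parts of $g(s)$ both have mean at least $\theta/2$, and $\|g(s)\|_2\leqslant C$. By Cauchy--Schwarz, $\PP(\pm g(s)\geqslant\theta/4)\geqslant2\alpha$ with $\alpha=\theta^2/C$. Define
\[
\psi_\pm=\min\big\{1,(\pm8g(s)/\theta-1)_+\big\}\;,\qquad f_\pm=\big(2\alpha-P_{(L-1)s}\psi_\pm\big)_+\;.
\]
The fields $\psi_\pm$ are local at scale $\sqrt s$ and have mean at least $2\alpha$. So $f_\pm$ is local at scale $\sqrt{Ls}$, with constants independent of $L$, and \eqref{e:lln} gives $\EE f_\pm\leqslant C_\theta L^{-1/4}$. By Proposition~\ref{p:key} we can fix $L$ such that
\[
\mathbb Q\big(f_\pm(Y_{Ls})>\alpha\big)\leqslant\tfrac18\;.
\]
Next, the field
\[
f_0=\int_s^{Ls}P_{Ls-r}\big[b(r)^2\big]\ud r
\]
is local at scale $\sqrt{Ls}$, with constants depending on $L$. By Proposition~\ref{p:key} again, we can fix $M$ such that $\mathbb Q(f_0(Y_{Ls})>M)\leqslant\frac14$.

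With $\mathbb Q$-probability at least $\frac12$, the point $y=Y_{Ls}$ therefore satisfies $f_\pm(y)\leqslant\alpha$ and $f_0(y)\leqslant M$. For such $y$, let $\mathbf W$ be the law on $[s,Ls]$ of a backward Brownian motion started at $(Ls,y)$. Both events
\[
A_\pm=\{\pm g(s,Y_s)\geqslant\theta/8\}
\]
have $\mathbf W$-probability at least $P_{(L-1)s}\psi_\pm(y)\geqslant\alpha$. By Girsanov's theorem, the relative entropy of $\mathbf W$ with respect to $\bP_{Ls,y}$ equals $f_0(y)/2$. The entropy inequality gives
\[
\mathbf W(A_\pm)\log\frac1{\bP_{Ls,y}(A_\pm)}\leqslant\frac M2+\log2\;.
\]
Hence $\bP_{Ls,y}(A_\pm)\geqslant e^{-(M+1)/\alpha}$ for both signs, and $V_s(y)\geqslant(\theta/8)^2e^{-(M+1)/\alpha}$. This proves \eqref{e:claim}.

\medskip\noindent
\emph{Step 2: the total variance is bounded.} Let $s_j=L^{-j}$ for $0\leqslant j\leqslant n$, and suppose that $\kappa\leqslant s_n$. Put $\hat g(t)=T_{s_n,t}g(s_n)$, and define $\hat V_s$ like $V_s$ with $\hat g$ in place of $g$. The process $\hat g(s_j,Y_{s_j})$ is a martingale in $j$. Orthogonality of its increments and Proposition~\ref{p:key} give
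\[
\sum_{j=1}^n\EE\,T_{s_{j-1},1}\hat V_{s_j}\leqslant\EE\,T_{s_n,1}\big[g(s_n)^2\big]\leqslant C\;,
\]
with $C$ independent of $n$. By \eqref{e:rep}, $V_{s_j}\leqslant2\hat V_{s_j}+2T_{s_j,s_{j-1}}[E_{s_n,s_j}^2]$. Using \eqref{e:crude} for the last term, we get
\[
\sum_{j=1}^n\EE\,T_{s_{j-1},1}V_{s_j}\leqslant C+Cn\kappa^2s_n^{-3}\;.
\]
Choose first $n$ large and then $\kappa$ small, so that the right side is less than $n\beta$. By \eqref{e:claim}, there is $s\in[s_n,1]$ with $\|g(s)\|_1<\theta$.

\medskip\noindent
\emph{Step 3: conclusion.} Apply \eqref{e:rep} between this time $s$ and time $1$. Since $g(1)$ is centred, Proposition~\ref{p:key} gives
\[
\|g(1)\|_1\leqslant2\,\EE\,T_{s,1}|g(s)|+2\|E_{s,1}\|_1\leqslant C\theta^\gamma+C\kappa/s_n\;,
\]
with $C$ independent of $\theta$. This is as small as we wish if we choose $\theta$ and then $\kappa$ small. Finally, $u(1)-u'(1)=P_1(v-v')+\partial_1g(1)$, and for all $h>0$
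\[
\|\partial_1g(1)\|_1\leqslant\frac2h\|g(1)\|_1+h\|\partial_1^2g(1)\|_1\;.
\]
The last norm is bounded by \eqref{e:smooth}, which finishes the proof.
\end{proof}

\section{Moments and locality}\label{sec:apriori}

In this section we prove Proposition~\ref{p:local}. We take $v$ bounded and $(\Lambda,\ve)$-admissible. Constants depend on $\Lambda$ and on the exponents, but not on $\ve$. Any estimate proved at $t=1$ thus extends to all $t>0$ by scaling.

\begin{lemma}\label{l:moments}
For all $p\geqslant1$ and $t>0$, $\|u(t)\|_p\leqslant C_p\,t^{-1/2}$.
\end{lemma}

\begin{proof}
Let $\varphi$ be a Schwartz function. By \eqref{e:var}, \eqref{e:rho} and an integration by parts,
\[
\|D\langle u(1),\varphi\rangle\|_{L^2}^2\leqslant\Lambda^2\big(\|\varphi\|_{L^2}^2+\langle u(1),\partial_1(\varphi^2)\rangle\big)\;.
\]
Hence \eqref{e:poinc} gives
\[
\|\langle u(1),\varphi\rangle\|_{2p}^2\leqslant C_p\big(\|\varphi\|_{L^2}^2+\|\langle u(1),\partial_1(\varphi^2)\rangle\|_p\big)\;.
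\]
Starting from \eqref{e:var} and doubling $p$, we find that $\|\langle u(1),\varphi\rangle\|_p\leqslant C_{p,\varphi}$ for all $p$ and $\varphi$. In particular, $\|P_{at}u(t)\|_p\leqslant C_{p,a}t^{-1/2}$ for $a>0$.

Now let $p$ be even, and set $m(t)=\EE[u(t)^p]$ and $\sigma=|u|^{p/2}\operatorname{sgn}u$. By stationarity,
\[
m'=-\tfrac{p(p-1)}2\,\EE\big[u^{p-2}|\nabla u|^2\big]\leqslant-\EE|\nabla\sigma|^2\;.
\]
Since $|u(x)-u(0)|^p\leqslant2^p|\sigma(x)-\sigma(0)|^2$, we have $\|u-P_{at}u\|_p^p\leqslant C_p\,at\,\EE|\nabla\sigma|^2$. Therefore
\[
m\leqslant-C_p\,at\,m'+C_{p,a}t^{-p/2}\;.
\]
Taking $a$ small, we conclude by \eqref{e:ode}.
\end{proof}

For $N\geqslant3$, put $\omega_t(x)=t^{-1}\langle x/\sqrt t\rangle^{-N}$. These weights satisfy $P_a\omega_t\leqslant C_N\,\omega_{t+a}$ for all $a,t>0$.

\begin{lemma}\label{l:kernel}
For all $p$ and $N$, $\|k(t,x;z)\|_p\leqslant C_{p,N}\,\omega_t(x-z)$.
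\end{lemma}

\begin{proof}
We may take $t=1$ and $z=0$. By \eqref{e:seen} and Lemma~\ref{l:moments}, for $s\leqslant1$ and all $q\geqslant1$,
\[
\big(\EE\bE_0|X_s|^q\big)^{1/q}\leqslant C_q+\int_0^s\|u(r)\|_q\ud r\leqslant C_q\;.
\]
So $\int\langle x\rangle^Nk(s,x;0)\ud x$ has bounded moments of all orders, for every $N$. By Lemmas~\ref{l:moments} and~\ref{l:reg}, and a sum over unit squares, the same holds for the supremum of $|u(s,x)|/\langle x\rangle$ over $[\frac18,1]\times\RR^2$. The claim now follows from Lemma~\ref{l:smoothing}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:local}]
Define
\[
H(t)=-\frac12\int_0^tP_{t-s}\big[u(s)^2-\EE u(s)^2\big]\ud s\;.
\]
Condition (b) follows from Duhamel's formula and \eqref{e:rho}. Let $r\leqslant\ve^2$ be as in Definition~\ref{def:adm}. By \eqref{e:chain} and Lemma~\ref{l:kernel},
\[
\|D_yu(t,x)\|_p\leqslant C\,\omega_{t+r}(x-y)\;.
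\]
With H\"older's inequality and Lemma~\ref{l:moments}, this yields
\[
\|D_yH(t,x)\|_p\leqslant C\int_0^ts^{-1/2}P_{t-s}\omega_{s+r}(x-y)\ud s\leqslant C\sqrt t\,\omega_{t+r}(x-y)\;.
\]
We have $t\int\omega_{t+r}^2\leqslant C$ for all $t$. If $t>\ve^2$, then also
\[
t\int_{|y_2|>R\sqrt t}\omega_{t+r}(y)^2\ud y\leqslant CR^{2-2N}\;.
\]
Since $N$ is arbitrary, the two inequalities in \eqref{e:poinc} give condition (c), and they bound all moments of $H(t)$ for every $t>0$. Condition (a) then follows from Lemma~\ref{l:reg}.

All these bounds are independent of $\sup|v|$. For unbounded $v$ and its truncations, the solutions converge by \eqref{e:contr} and their moments are bounded by those of the data. So the potentials converge too, and (a)--(c) pass to the limit.
\end{proof}

\section{The environment seen from the polymer}\label{sec:key}

We now prove Proposition~\ref{p:key}. By scaling, we may assume that the observable $f$ is local at scale $1$, that it is evaluated at time $1$, and that $\ve<1$. Until the last step we also assume $0\leqslant f\leqslant1$. Put
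\[
G(t)=T_{1,t}f\in[0,1]\;.
\]
We write $O(s^{-\infty})$ for a quantity bounded by $C_Ns^{-N}$ for every $N$, where $C_N$ depends only on the locality constants.

The drift can steer the polymer horizontally towards places where $G$ is large, but it has no effect on the vertical coordinate. If such places are rare at time $s$, only a few horizontal strips contain them, and a polymer started much later is unlikely to be in one of these strips. We first establish the independence needed to count the strips.

\subsection{Approximation by a field of finite range}

\begin{lemma}\label{l:finite}
For $s\geqslant2$ there is a stationary field $G^{\loc}$ such that $G^{\loc}(x)$ depends only on the noise in $\{|y_2-x_2|\leqslant2s\}$ and
\[
\|G(s)-G^{\loc}\|_1=O(s^{-\infty})\;.
\]
\end{lemma}

\begin{proof}
For $1\leqslant r\leqslant s$, let $f^{\loc}(y)$ and $b^{\loc}(r,y)$ be the conditional expectations of $f(y)$ and $b(r,y)$ given the noise in the horizontal strip of half-width $s$ around $y$. We further truncate $b^{\loc}$ at $\pm s$. The fields $f$ and $b(r)$ are local at scale $\sqrt s$, so uniformly in $r$
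\[
\|f-f^{\loc}\|_2+\|b(r)-b^{\loc}(r)\|_2=O(s^{-\infty})\;.
\]
Consider the polymer with drift $b^{\loc}$, started at $(s,x)$ and killed when its second coordinate moves a distance $s$ from $x_2$. Let $G^{\loc}(x)$ be the expectation of $f^{\loc}(Y_1)$ for this polymer, with value zero if it is killed. This field has the required range.

Killing has probability at most $Ce^{-s/2}$. By Girsanov's theorem and Pinsker's inequality,
\[
|G(s)-G^{\loc}|\leqslant Ce^{-s/2}+T_{1,s}|f-f^{\loc}|+\Big(\int_1^sT_{r,s}\big[|b(r)-b^{\loc}(r)|^2\big]\ud r\Big)^{1/2}\;.
\]
Take expectations and apply \eqref{e:crude}, which costs only a power of $s$.
\end{proof}

\subsection{Induction on scales}

\begin{lemma}\label{l:step}
There is $s_*$, depending only on the locality constants, such that for $s\geqslant s_*$ and $a\geqslant0$
\[
\PP\big(G(s,0)>a\big)\leqslant s^{-7}\qquad\Longrightarrow\qquad\PP\big(G(s^3,0)>a+s^{-1/3}\big)\leqslant s^{-21}\;.
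\]
\end{lemma}

\begin{proof}
Let $t=s^3$ and $Q=[-s^2,s^2]^2$, and place a square grid of mesh $1/s$ on $Q$. It has $O(s^6)$ points. Each of the following holds outside an event of probability $O(s^{-\infty})$.
\begin{enumerate}
\item[1.] $|\nabla G(s)|\leqslant C$ on $Q$. Indeed, \eqref{e:smooth} and a union bound show that $|b|\leqslant1$ on $[s-1,s]\times2Q$. Since $0\leqslant G\leqslant1$, the interior gradient estimate for \eqref{e:G} with bounded drift applies \cite{LSU}.
\item[2.] $|G(s)-G^{\loc}|\leqslant1/s$ at all grid points. This follows from Lemma~\ref{l:finite} and a union bound.
\item[3.] $\bP_{t,0}(Y_s\notin Q)\leqslant1/s$. This follows from the second bound in \eqref{e:crude}, because $s^2=s^{1/2}\sqrt t$.
\end{enumerate}

Divide $Q$ into $O(s)$ horizontal strips of equal height between $5s$ and $6s$. Call a strip \emph{bad} if it contains a grid point at which $G^{\loc}>a+1/s$. By the hypothesis and Lemma~\ref{l:finite}, this inequality holds at a given point with probability at most $2s^{-7}$. A strip contains $O(s^5)$ grid points, so it is bad with probability at most $Cs^{-2}$.

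Number the strips consecutively. Those of even index are bad independently of one another, and so are those of odd index. The probability that one of these two families contains $22$ bad strips is therefore at most $2(Cs\cdot s^{-2})^{22}$.

For large $s$, we conclude that with probability at least $1-s^{-21}$ properties 1--3 hold and there are at most $42$ bad strips. On this event, properties 1 and 2 give $G(s)\leqslant a+C/s$ on every strip that is not bad. Under $\bP_{t,0}$, the second coordinate of $Y_s$ is Gaussian with variance $t-s$. It lies in a given strip with probability at most $Cs/\sqrt t=Cs^{-1/2}$. Using property 3 and $G\leqslant1$, we obtain
\[
G(t,0)=\bE_{t,0}G(s,Y_s)\leqslant a+Cs^{-1}+Cs^{-1/2}\leqslant a+s^{-1/3}\;.\qedhere
\]
\end{proof}

\subsection{Proof of Proposition~\ref{p:key}}

\begin{proof}
Let $\delta=\EE f$. For $0\leqslant f\leqslant1$ we show that
\begin{equation}\label{e:bounded}
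\EE G(t)\leqslant C\delta^{1/90}\qquad\text{for all }t\geqslant1\;.
\end{equation}
If $\delta=0$, this follows from \eqref{e:crude}. Otherwise put $\tau=\delta^{-1/30}$. We may assume $\tau\geqslant s_*\geqslant2$, since $G\leqslant1$. For $t\leqslant\tau$, \eqref{e:crude} gives $\EE G(t)\leqslant\delta^{29/30}$.

For $t>\tau$, write $t=s_0^{3^n}$ with $n\geqslant0$ and $s_0\in[\tau,\tau^3]$. Let $a_0=s_0^8\delta\leqslant\delta^{1/5}$. By \eqref{e:crude} and Markov's inequality,
\[
\PP\big(G(s_0,0)>a_0\big)\leqslant s_0^{-7}\;.
\]
We can thus apply Lemma~\ref{l:step} $n$ times, which gives
\[
\PP\Big(G(t,0)>a_0+\sum_{j\geqslant0}s_0^{-3^j/3}\Big)\leqslant t^{-7}\;.
\]
Hence $\EE G(t)\leqslant\delta^{1/5}+C\tau^{-1/3}+\tau^{-7}$, which proves \eqref{e:bounded}.

For a general local field $f\geqslant0$, write $f=\sum_{j\geqslant0}f_j$ with $f_j=\min\{1,(f-j)_+\}$. The fields $f_j$ are local with the same constants as $f$, and
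\[
\EE f_j\leqslant\min\big\{\delta,\ C(1+j)^{-360}\big\}\;.
\]
Therefore $(\EE f_j)^{1/90}\leqslant C\delta^{1/180}(1+j)^{-2}$. Summing \eqref{e:bounded} over $j$ finishes the proof.
\end{proof}

\section{Beyond the critical dimension}\label{sec:super}

The second bound in \eqref{e:energy} comes from the nonlinearity, and at small times it improves on the bound for the heat equation when $d>2$. It makes the velocity integrable at $t=0$ when $d<5$.

\begin{proof}[Proof of Theorem~\ref{thm:super}]
Let $e_\ve(t)=\EE[u_\ve(t)^2]$. By \eqref{e:energy}, $e_\ve(t)\leqslant C_\lambda t^{-(d+1)/3}$ uniformly in $\ve$, and
\[
\int_s^\infty\EE|\nabla u_\ve|^2\ud t\leqslant e_\ve(s)\;.
\]
On compact subsets of $(0,\infty)\times\RR^d$, the fields $u_\ve$ are thus bounded in probability in $L^2_tH^1_x$. By the equation, $\partial_tu_\ve$ is bounded in probability in $L^1_tH^{-N}_x$ for large $N$. The Aubin--Lions--Simon lemma \cite{Simon} gives tightness in $L^2_{\loc}$.

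This topology lets us pass to the limit in $u_\ve^2$. Every limit point $U$ is therefore a weak solution. In particular, it has a version that is continuous in $t>0$ with values in distributions. By \eqref{e:rho}, it satisfies $\partial_1U\leqslant1/t$.

Since $d\leqslant4$,
\[
\int_0^t\sqrt{e_\ve(s)}\ud s\leqslant C_\lambda\,t^{(5-d)/6}\;.
\]
By \eqref{e:initial} and Fatou's lemma, the stated bound on $U(t)-\lambda\eta$ holds for almost every $t$. It then holds for every $t$ by continuity.

Finally, suppose that $U$ is Gaussian. For every nonnegative test function $\psi$ on $(0,\infty)\times\RR^d$, the variable $\langle\partial_1U,\psi\rangle$ is Gaussian and bounded above, hence deterministic. So $\langle U(t),\partial_1\varphi\rangle$ is deterministic for all $t$ and $\varphi$. This contradicts its convergence to $\lambda\langle\eta,\partial_1\varphi\rangle$ as $t\to0$.
\end{proof}

\appendix
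\section{Appendix}

\subsection{Regularity of stationary solutions}

\begin{lemma}\label{l:reg}
Let $u$ be a stationary solution of the Burgers equation on $[\frac14,1]\times\RR^2$ whose $C^k$ norms on compact sets have finite moments. Suppose that $\|u(t)\|_p\leqslant C_p$ for all $t$ and $p$. Then the supremum over $[\frac12,1]\times B_1$ of each derivative of $u$ has moments bounded in terms of $(C_p)$. The same holds for a solution $H$ of the second equation in Definition~\ref{def:sol}(b) that has the same qualitative properties and satisfies $\|H(t)\|_p\leqslant C_p$.
\end{lemma}

\begin{proof}
Let $\|\cdot\|_{\alpha,p}$ be the norm of $C^\alpha(\RR^2;L^p(\PP))$. For $0<s\leqslant1$,
\[
\|\nabla^jP_sf\|_{\alpha+1/2,p}\leqslant Cs^{-j/2-1/4}\|f\|_{\alpha,p}\;,\qquad\|f^2\|_{\alpha,p}\leqslant C\|f\|_{\alpha,2p}^2\;.
\]
We apply these bounds to Duhamel's formula
\[
u(t)=P_{t-s}u(s)-\frac12\int_s^t\partial_1P_{t-r}\big[u(r)^2\big]\ud r\;.
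\]
A bound on $\|u\|_{\alpha,2p}$ on one time interval then gives a bound on $\|u\|_{\alpha+1/2,p}$ on a slightly shorter one. Iteration bounds all spatial derivatives in every $L^p(\PP)$. The equation controls the time derivatives, and the Sobolev embedding gives the suprema. The claim for $H$ follows from its own Duhamel formula.
\end{proof}

\subsection{Smoothing of the particle density}

\begin{lemma}\label{l:smoothing}
Let $k_s$, for $s\in[\frac18,1]$, be random probability densities on $\RR^2$ that solve \eqref{e:FP}. Suppose that
\[
Z=\sup_{s,x}\frac{|u(s,x)|}{\langle x\rangle}\qquad\text{and}\qquad\int\langle x\rangle^Nk_s(x)\ud x
\]
have moments of all orders, uniformly in $s$, for every $N$. Then so does $\sup_x\langle x\rangle^Nk_1(x)$, with bounds depending only on those assumed.
\end{lemma}

\begin{proof}
Put $n_{a,N}(s)=\|\langle x\rangle^Nk_s\|_{L^a}$. If $1/a-1/a'=1/3$, then Duhamel's formula and Young's inequality give
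\[
n_{a',N}(s)\leqslant C(s-s_0)^{-1/3}n_{a,N}(s_0)+CZ\int_{s_0}^s(s-r)^{-5/6}n_{a,N+1}(r)\ud r\;.
\]
Apply this with $(a,a',s_0)$ equal to $(1,\frac32,\frac18)$, then $(\frac32,3,\frac14)$, then $(3,\infty,\frac12)$. At each step, take $s\geqslant2s_0$ and use H\"older's inequality in $\PP$.
\end{proof}

\begin{thebibliography}{CMT25}
\bibitem[BQS11]{BQS} M.~Bal\'azs, J.~Quastel, T.~Sepp\"al\"ainen. Fluctuation exponent of the KPZ/stochastic Burgers equation. \emph{J. Amer. Math. Soc.} 24, 2011.
\bibitem[CD25]{CD} B.~Castillo, A.~Dunlap. McKean--Vlasov limits of scaling-critical reaction-diffusion equations with random initial data. arXiv:2509.06260.
\bibitem[CGT24]{CGT} G.~Cannizzaro, M.~Gubinelli, F.~Toninelli. Gaussian fluctuations for the stochastic Burgers equation in dimension $d\geqslant2$. \emph{Comm. Math. Phys.} 405, 2024.
\bibitem[CM26]{CM} I.~Chevyrev, H.~Mirsajjadi. Subcritical non-linear heat equations via spectral gap. arXiv:2608.28317.
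\bibitem[CMT25]{CMT} G.~Cannizzaro, Q.~Moulard, F.~Toninelli. Superdiffusive central limit theorem for the stochastic Burgers equation at the critical dimension. arXiv preprint, 2025.
\bibitem[CS10]{CS} L.~Caffarelli, P.~Souganidis. Rates of convergence for the homogenization of fully nonlinear uniformly elliptic pde in random media. \emph{Invent. Math.} 180, 2010.
\bibitem[CSZ23]{CSZ} F.~Caravenna, R.~Sun, N.~Zygouras. The critical 2d stochastic heat flow. \emph{Invent. Math.} 233, 2023.
\bibitem[DG22]{DG} A.~Dunlap, Y.~Gu. A forward-backward SDE from the 2D nonlinear stochastic heat equation. \emph{Ann. Probab.} 50, 2022.
\bibitem[EVZ93]{EVZ} M.~Escobedo, J.~L.~V\'azquez, E.~Zuazua. A diffusion-convection equation in several space dimensions. \emph{Indiana Univ. Math. J.} 42, 1993.
\bibitem[FLR10]{FLR} Y.~Fyodorov, P.~Le Doussal, A.~Rosso. Freezing transition in decaying Burgers turbulence and random matrix dualities. \emph{Europhys. Lett.} 90, 2010.
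\bibitem[FM00]{FM} L.~Frachebourg, Ph.~A.~Martin. Exact statistical properties of the Burgers equation. \emph{J. Fluid Mech.} 417, 2000.
\bibitem[GRZ25]{GRZ} S.~Gabriel, T.~Rosati, N.~Zygouras. The Allen--Cahn equation with weakly critical random initial datum. \emph{Probab. Theory Related Fields} 192:1373--1446, 2025. arXiv:2311.04628.
\bibitem[HLR22]{HLR} M.~Hairer, K.~L\^e, T.~Rosati. The Allen--Cahn equation with generic initial datum. arXiv:2201.08426.
\bibitem[LSU68]{LSU} O.~Lady\v{z}enskaja, V.~Solonnikov, N.~Ural'ceva. \emph{Linear and quasi-linear equations of parabolic type}. American Mathematical Society, 1968.
\bibitem[Nua06]{Nualart} D.~Nualart. \emph{The Malliavin calculus and related topics}. Second edition, Springer, 2006.
\bibitem[PY26]{PY} C.~Piernot, K.~Ying. Central limit theorem for the Allen--Cahn equation with supercritical random initial conditions. arXiv:2604.08623.
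\bibitem[Sim87]{Simon} J.~Simon. Compact sets in the space $L^p(0,T;B)$. \emph{Ann. Mat. Pura Appl.} 146, 1987.
\end{thebibliography}

\end{document}
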